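\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\De}{\Delta}
\newcommand{\Om}{\Omega}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\tw}{\widetilde w}
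\newcommand{\bw}{\overline w}
\newcommand{\app}{^{\mathrm{app}}}
\newcommand{\inn}{^{\mathrm{in}}}
\newcommand{\out}{^{\mathrm{out}}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Bog}{Bog}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Approximation theorems for the Navier--Stokes equations]{Approximation theorems for the Navier--Stokes equations and the Bardos--Tartar conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two global approximation theorems for the Navier--Stokes equations, with no smallness assumptions. The first holds in every dimension $n\geq2$: a smooth solution defined near a compact spacetime set whose time slices have connected complements can be approximated, with any number of derivatives, by a smooth solution of the unforced equations on all of~$\RR^{n+1}$. The second concerns finite energy flows on the square two-dimensional torus. We show that the states lying on solutions that exist for all positive and negative times are dense in the energy norm. This proves the conjecture of Bardos and Tartar for periodic flows.
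\end{abstract}
\maketitle

\section{Introduction}

Runge's theorem on holomorphic approximation was extended to linear elliptic equations by Lax~\cite{Lax}, Malgrange~\cite{Malgrange} and Browder~\cite{Browder}: a solution defined near a compact set with connected complement is a limit of solutions defined everywhere. Jones~\cite{Jones} treated the heat equation, and Enciso, Garc\'ia-Ferrero and Peralta-Salas~\cite{EGP} developed the theory for general linear parabolic operators and used it to prescribe the motion of local hot spots. Similar results are now known for the Schr\"odinger equation~\cite{EP} and for the unsteady Stokes system~\cite{HS,CK}.

All these theorems are linear. When they are applied to nonlinear evolution equations, as in the works on vortex reconnection~\cite{ELP,EP}, one uses a regime in which the nonlinearity is small or cancels. This is not just a defect of the method. Every solution of $\pd_tu=\De u-u^3$ on $\RR^n\times(0,\infty)$ obeys $|u|\leq(2t)^{-1/2}$, so the only solution on~$\RR^{n+1}$ is zero and global approximation fails completely.

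In this paper we show that global approximation does hold, for solutions of any size, for the Navier--Stokes equations
\begin{equation}\label{NS}
\pd_tu-\De u+u\cdot\nabla u+\nabla p=f\,,\qquad \Div u=0\,.
\end{equation}
The viscosity has been scaled to one. We say that the equations are \emph{unforced} when $f=0$.

\subsection*{Global approximation in Euclidean space}

For a set $\Om\subset\RR^{n+1}$ we write $\Om(t):=\{x:(x,t)\in\Om\}$. The norm of $C^l(\Om)$ is the supremum over~$\Om$ of all spacetime derivatives of order at most~$l$.

\begin{theorem}\label{T1}
Let $n\geq2$ and let $\Om\subset\RR^{n+1}$ be a compact set such that $\RR^n\setminus\Om(t)$ is connected for all~$t$. Let $v$, with some pressure, be a smooth solution of the unforced Navier--Stokes equations in a neighborhood of~$\Om$. For any integer $l\geq0$ and any $\de>0$ there is a smooth solution $(u,p)$ of the unforced equations on~$\RR^{n+1}$ such that
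\[
\|u-v\|_{C^l(\Om)}<\de\,.
\]
\end{theorem}

The topological hypothesis is that of the linear theory. It cannot be dropped, since the potential flow of a point source has nonzero flux through a sphere. The theorem shows that any robust phenomenon displayed by a local flow, at any Reynolds number, also occurs in a global one. In fact a single flow displays all of them, as in Birkhoff's theorem on universal entire functions:

\begin{corollary}\label{C1}
There is a smooth solution~$u$ of the unforced equations on~$\RR^{n+1}$ such that, for all $\Om,v,l,\de$ as in Theorem~\ref{T1}, some $a\in\RR^n$ satisfies $\|u(\cdot+a,\cdot)-v\|_{C^l(\Om)}<\de$.
\end{corollary}

In the linear theory one cuts off~$v$, which creates a force outside~$\Om$, and then sweeps the force to infinity. Sweeping produces enormous velocities near the force, so the nonlinearity cannot be treated as a perturbation. We proceed in two steps. We first allow the vorticity to be transported by $u+b$, where the drift~$b$ is an arbitrary divergence-free field supported in a ball. With this freedom the equation can be made linear wherever the solution is large. We then produce~$b$ as the Stokes drift of rapidly oscillating potential flows, generated in a slightly smaller ball and exponentially small far from it. The support of the force shrinks only slightly, but by a factor that does not depend on the solution, so the process can be iterated.

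Several ingredients of this argument are borrowed. The averaged equation with drift is that of Craik and Leibovich~\cite{CL} for currents under water waves. Large potential flows are the basis of Coron's return method~\cite{Coron,CMS}, and Glass and Horsin~\cite{GH} combined them with Runge's theorem. Generating Lie brackets by fast oscillations is a standard device in control theory~\cite{Liu}, and oscillating controls were applied to fluids by Agrachev and Sarychev~\cite{AS}.

\subsection*{Global approximation on the flat torus}

Theorem~\ref{T1} gives no bound on~$u$ at spatial infinity. For the Stokes system some growth is unavoidable~\cite{HS}, and we do not know whether the same is true here. Our second result is an approximation theorem within the class of finite energy solutions, in which $\Om$ is a time slab.

Let $\TT:=\RR/2\pi\ZZ$, let $H$ be the space of divergence-free $L^2$ fields on~$\TT^2$ with zero mean, and fix a time-independent force $f\in H$, which may be zero. Equation~\eqref{NS} defines a semigroup $S(t)$ on~$H$. Bardos and Tartar~\cite{BT} conjectured in 1973 that the range of the two-dimensional Navier--Stokes semigroup is dense, as it is for the heat equation. Let $\cG\subset H$ be the set of values $u(0)$ of the solutions $u\in C(\RR;H)$ defined for all times, so that $\cG\subset S(t)H$ for every $t>0$. Constantin, Foias, Kukavica and Majda~\cite{CFKM} proved that $\cG$ is dense in~$H$ for the weaker norm of~$H^{-1}$. To our knowledge this has remained the best result on the conjecture; see~\cite{GT} for a discussion and for the behavior of related equations.

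\begin{theorem}\label{T2}
For every $f\in H$, the set $\cG$ is dense in~$H$ in the $L^2$ norm. In particular, $S(t)H$ is dense in~$H$ for every $t>0$.

If $f$ is smooth, then for any smooth $H$-valued solution~$v$ on $\TT^2\times[0,T]$, any~$l$ and any $\de>0$ there is a smooth solution~$u$ on $\TT^2\times\RR$ with $\|u-v\|_{C^l(\TT^2\times[0,T])}<\de$.
\end{theorem}

Thus an unforced viscous flow that has been decaying for an arbitrarily long time can be found arbitrarily close to any prescribed state. The proof starts from the solutions constructed in~\cite{CFKM}, whose low Fourier modes are prescribed at time zero. The new point is that the dissipation caused by these modes just before that time almost exhausts a monotone quantity. Together with the logarithmic gaps between sums of two squares, this makes the high modes small in a subcritical norm, and the viscosity then removes them. The argument uses the enstrophy identity, and does not cover no-slip boundaries or three dimensions.

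Section~\ref{S.Stokes} collects notation and standard facts about the Stokes system. The oscillating potential flows are constructed in Section~\ref{S.waves} and used to sweep forces in Section~\ref{S.sweep}. Theorem~\ref{T1} and its corollary are proved in Section~\ref{S.T1}. Section~\ref{S.T2}, which can be read independently, contains the proof of Theorem~\ref{T2}.

\section{The Stokes system with lower order terms}\label{S.Stokes}

For vector fields $a,w$ we set
\[
\cB(a,w)_i:=\sum_ja_j(\pd_jw_i-\pd_iw_j)\,,\qquad [a,w]:=a\cdot\nabla w-w\cdot\nabla a\,.
\]
If $w$ is regarded as a 1-form, then $\cB(a,w)=i_a\,dw$. In particular $\cB(a,\nabla q)=0$. Since $u\cdot\nabla u-\cB(u,u)$ is a gradient, we will write the nonlinear term of~\eqref{NS} as $\cB(u,u)$, and the pressure~$p$ may change from line to line. When there are no boundary terms,
\begin{equation}\label{adj}
\int\cB(a,w)\cdot\vp\,dx=\int\sum_{i,j}w_i\,\pd_j(\vp_ja_i-a_j\vp_i)\,dx\,.
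\end{equation}

On a bounded connected Lipschitz open set~$O$ there is a Bogovskii operator $\Bog:C^\infty_c(O)\to C^\infty_c(O;\RR^n)$. It is linear, bounded from $H^k_0$ to $H_0^{k+1}$ for every $k\geq0$, and satisfies $\Div\Bog h=h$ whenever $\int h=0$ \cite[Section~III.3]{Galdi}.

Let $D\subset\RR^n$ be a ball and $Q:=\overline D\times[0,T]$. We denote by $\cX$ the space of smooth vector fields on~$Q$ that vanish to infinite order at $t=0$, and by $\cX_\sigma$ the subspace of those that are divergence-free and vanish on~$\pd D$. For integers $s\geq0$ we use the parabolic Sobolev norms
\[
\|w\|_s^2:=\sum_{2j+|\alpha|\leq2s}\|\pd_t^j\pd_x^\alpha w\|_{L^2(Q)}^2\,.
\]
They are algebra norms for $s\geq n$, and $\|w\|_{C^l(Q)}\leq C\|w\|_{l+n}$. We also have the interpolation inequalities
\begin{equation}\label{interp}
\|\nabla w\|_s\leq C\|w\|_s^{\frac12}\|w\|_{s+1}^{\frac12}\,,\qquad \|w\|_s\leq C\|w\|_0^{\frac1{s+1}}\|w\|_{s+1}^{\frac s{s+1}}\,.
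\end{equation}
For $F\in\cX$, the Stokes system $\pd_tw-\De w+\nabla p=F$ has a unique solution $w\in\cX_\sigma$, and
\begin{equation}\label{Stokes}
\|w\|_{s+1}+\|\nabla p\|_s\leq C_s\|F\|_s\,.
\end{equation}
This classical estimate follows from the $L^2$ theory, applied to each time derivative, and the regularity of the stationary system~\cite{Temam}.

\begin{lemma}\label{L.lin}
Let $L:=\pd_t-\De+R$, where the linear operator $R:\cX\to\cX$ acts at each fixed time and satisfies, for all $s\geq0$,
\[
\|R(t)w\|_{L^2(D)}\leq K\|w\|_{H^1(D)}\,,\qquad\|Rw\|_s\leq K_s(\|w\|_s+\|\nabla w\|_s)\,.
\]
For each $F\in\cX$ there is a unique $w=:L^{-1}F\in\cX_\sigma$ with $Lw+\nabla p=F$. It satisfies $\|w\|_0\leq C(K)\|F\|_0$ and, with $C_s$ independent of~$R$,
\begin{equation}\label{lin}
\|w\|_{s+1}+\|\nabla p\|_s\leq C_s\big(\|F\|_s+K_s^{2s+2}\|w\|_0\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
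The first bound is the energy estimate. By~\eqref{interp},
\[
\|Rw\|_s\leq CK_s\|w\|_0^{\frac1{2s+2}}\|w\|_{s+1}^{1-\frac1{2s+2}}\,,
\]
so \eqref{lin} follows from \eqref{Stokes} and Young's inequality. These a priori bounds give uniqueness and, by the method of continuity, existence.
\end{proof}

\begin{lemma}\label{L.nonlin}
Let $L$ be as above and let $N:\cX\times\cX\to\cX$ be bilinear, with $\|N(a,w)\|_s\leq C_s\|a\|_s\|\nabla w\|_s$ for all $s\geq n$. Fix $s\geq n$ and suppose that $\|L^{-1}F\|_{s+1}\leq\Lambda\|F\|_s$ on~$\cX$. If $\Lambda^2\|F\|_s$ is smaller than a positive constant independent of~$L$, there is $z\in\cX_\sigma$ with
\[
Lz+N(z,z)+\nabla p=F\,,\qquad\|z\|_{s+1}\leq2\Lambda\|F\|_s\,.
\]
The higher norms of~$z$ are bounded in terms of those of $F$ and~$L^{-1}$.
\end{lemma}

\begin{proof}
The iteration $z_0:=0$, $z_{i+1}:=L^{-1}(F-N(z_i,z_i))$ is contractive in the ball $\|z\|_{s+1}\leq2\Lambda\|F\|_s$. For $s'>s$, \eqref{interp} gives
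\[
\|z_{i+1}\|_{s'+1}\leq C\big(\|F\|_{s'}+\|z_i\|_{s'}^{3/2}\|z_i\|_{s'+1}^{1/2}\big)\,.
\]
By induction on~$s'$ the iterates are bounded in every norm, so their limit lies in~$\cX_\sigma$.
\end{proof}

\section{Some technical lemmas on harmonic waves}\label{S.waves}

In this section $c>0$ is smaller than a suitable absolute constant, $\eta:=\sqrt c$, and $I$ is a compact time interval. We write $B_r$ for the open ball of radius~$r$ centered at the origin, and
\[
\cA:=\{1\leq|x|\leq2\}\,,\qquad\cA':=\{1-c<|x|<2+c\}\,.
\]
We consider smooth fields $F(x,t,\theta)$ that depend on a phase $\theta\in\TT$ and on an integer~$M$, which tends to infinity along some sequence. The mean in~$\theta$ is denoted by $\lan F\ran$, and $\pd_\theta^{-1}F$ is the primitive of $F-\lan F\ran$ with zero mean.

\begin{definition*}
A family $F$ is a \emph{wave} if it is supported in $\overline{B_{2+c}}\times I\times\TT$ and there is an \emph{exponent}~$\kappa$ such that all its derivatives in $(x,t,\theta)$ satisfy
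\begin{equation}\label{wave}
|\pd^\alpha F|\leq C_\alpha\,e^{\kappa\eta M}\,W(x)\,,\qquad W(x):=\min\{1,|x|^{-M/6}\}\,,
\end{equation}
with $C_\alpha$ independent of~$M$. A family is \emph{negligible} if it is the sum of a smooth gradient and a wave that vanishes for $x\in\cA$.
\end{definition*}

A negligible family can thus be written as $F=\nabla q+F\inn+F\out$, where $F\inn$ is smooth and supported in $\overline{B_1}\times I\times\TT$, and
\begin{equation}\label{out}
|\pd^\alpha F\out|\leq C_\alpha e^{\kappa\eta M}\,2^{-M/6}\,.
\end{equation}
The constants $C_\alpha$ may depend on~$c$ and on all the data. The exponents will depend only on the number of operations performed, and this distinction is essential. Derivatives, means and $\pd_\theta^{-1}$ preserve the exponent, and exponents add under products. Powers of~$M$, even if they depend on~$\alpha$, are absorbed by raising the exponent by one.

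Fix a radial function $\zeta\in C^\infty_c(\cA')$ equal to~1 near~$\cA$. If $G$ is divergence-free in~$\cA'$ and has zero flux through the spheres centered at the origin, set
\[
\cK G:=\zeta G-\Bog(\nabla\zeta\cdot G)\,,
\]
where $\Bog$ is applied separately on the two shells that form $\cA'\setminus\cA$. This field is divergence-free, supported in~$\cA'$ and equal to~$G$ on~$\cA$. On each shell $W$ varies by a factor of at most $e^{\eta M}$. Hence $\cK G$ is a wave of exponent $\kappa+1$ if $G$ satisfies~\eqref{wave} on~$\cA'$ and vanishes for $t\notin I$.

The Leray projection would destroy the decay of a wave. The first lemma provides a substitute.

\begin{lemma}\label{L.proj}
There is a linear operator~$\Pi$, depending on~$M$ and acting only in~$x$, such that for every wave~$F$ the field $\Pi F$ is a divergence-free wave and $\Pi F-F$ is negligible. The exponents increase at most by an absolute constant.
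\end{lemma}

\begin{proof}
Take $\nu\in\frac12+\ZZ$ with $M/6\leq\nu<M/6+1$, and write $|x|=e^\tau$. On the cylinder $\RR\times\mathbb S^{n-1}$, the operator $|x|^{\nu+2}\De|x|^{-\nu}$ acts on the product of $e^{i\omega\tau}$ and a spherical harmonic of degree~$j$ as multiplication by
\[
(i\omega-\nu-j)(i\omega-\nu+j+n-2)\,.
\]
This number has modulus at least $\frac14$, so the operator has an inverse that is bounded on every Sobolev space of the cylinder, uniformly in~$M$. Applying it to $|x|^{\nu+2}\Div(\zeta F)$ we obtain a solution of $\De q=\Div(\zeta F)$ on $\RR^n\setminus\{0\}$ with
\[
|\pd_x^\alpha\pd_{t,\theta}^{\alpha'}q|\leq C_{\alpha,\alpha'}\,e^{(\kappa+1)\eta M}|x|^{-\nu-|\alpha|}\,.
\]
The field $\zeta F-\nabla q$ is divergence-free away from the origin. Its flux through spheres is constant and, for large~$M$, tends to zero at infinity, so it vanishes. We set $\Pi F:=\cK(\zeta F-\nabla q)$. As $|x|^{-\nu}\leq Ce^{\eta M}W$ on~$\cA'$, this is a wave, and $\Pi F-F+\nabla(\zeta q)$ is a wave that vanishes on~$\cA$.
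\end{proof}

We now turn to brackets of potential flows. For harmonic functions $h,h'$ let $\mathbf j[h,h']:=h\nabla h'-h'\nabla h$. A direct computation gives
\begin{equation}\label{bracket}
[\nabla h,\nabla h']=\tfrac12\De\,\mathbf j[h,h']\,.
\end{equation}
Let $y:=x/|x|^2$. The Kelvin transforms $h^*(x):=|x|^{2-n}h(y)$ are harmonic, and
\[
\mathbf j[h^*,h'^*]=\cT\mathbf j[h,h']\,,\qquad(\cT G)(x):=|x|^{2-2n}\Big(\mathrm{Id}-2\frac{x\otimes x}{|x|^2}\Big)G(y)\,.
\]
Notice that $\cT G=|\det Dy|\,(Dy)^{-1}G(y)$. Hence the pairing of a 1-form with $\cT G$ equals the pairing of the same form, written in the coordinates~$y$, with~$G$.

\begin{lemma}\label{L.dense}
Consider the fields $\De\cT\big(\phi(e\cdot y)\,e'\big)$, where $e,e'$ are orthonormal vectors and $\phi\in C^\infty_c((\frac1{1+c},\infty))$. Their closed span in $C^\infty(\cA)$ contains the restriction of every divergence-free field $b\in C^\infty_c(B_{1+c})$.
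\end{lemma}

\begin{proof}
Let $\Psi$ be a distributional 1-form supported in~$\cA$ that annihilates these fields. Let $\Psi'$ be the form $\De\Psi$ written in the coordinates~$y$. Then $\Psi'$ annihilates $\phi(e\cdot y)e'$. The vector with components $e_i\de_{jk}-e_j\de_{ik}$, $1\leq k\leq n$, is orthogonal to~$e$, so $\pd_i\Psi'_j-\pd_j\Psi'_i$ annihilates $\phi(e\cdot y)$.

Helgason's support theorem \cite[Chapter~I]{Helgason} states that a compactly supported distribution whose Radon transform vanishes on the hyperplanes that miss a closed ball is supported in that ball. Therefore $d\Psi'=0$ for $|y|>\frac1{1+c}$, that is, $\De\,d\Psi=0$ in $B_{1+c}$. As $d\Psi$ vanishes in~$B_1$, it vanishes in $B_{1+c}$ by analyticity. So $\Psi$ is a gradient in $B_{1+c}$ and annihilates~$b$. We conclude by the Hahn--Banach theorem.
\end{proof}

The last lemma of this section shows that any divergence-free field is the drift of a wave that is a potential flow on~$\cA$. The building blocks are Kelvin transforms of deep water waves. The low cost $e^{\eta M}$ of using only high wave numbers is the phenomenon behind Lorentz's incomplete polynomials~\cite{Lorentz}.

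\begin{lemma}\label{L.drift}
Let $b(x,t)$ be smooth, divergence-free and compactly supported in $B_{1+c}\times\operatorname{int}I$. There are a sequence $M\to\infty$ and a divergence-free, negligible wave~$\xi$ with $\lan\xi\ran=0$ such that
\[
b_M:=\tfrac12\big\lan[\xi,\pd_\theta\xi]\big\ran\longrightarrow b\qquad\text{in }C^\infty(\{|x|\geq1\}\times I)\,.
\]
The exponents involved are bounded by an absolute constant.
\end{lemma}

\begin{proof}
Take $e,e',\phi$ as in Lemma~\ref{L.dense}. For $|y|\leq1$ write $\phi(e\cdot y)=\psi(\rho)$ with $\rho:=e^{2(e\cdot y-1)}$. The function $\psi$ is smooth on $[0,1]$ and vanishes for $\rho\leq1-2c$. Its Bernstein polynomials
\[
\psi_M(\rho):=\sum_{0\leq j\leq2cM}\psi\Big(1-\frac jM\Big)\binom Mj\rho^{M-j}(1-\rho)^j=\sum_{M/2\leq m\leq M}c_m\rho^m
\]
converge to $\psi$ in $C^\infty([0,1])$. Their coefficients satisfy
\begin{equation}\label{coef}
\sum_m|c_m|\leq C\sum_{j\leq2cM}\binom Mj2^j\leq C\,c^{-2cM}(1+2c)^M\leq Ce^{\eta M}\,.
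\end{equation}

Let $h_m$ and $h_m'$ be the real and imaginary parts of
\[
\exp\big(m(e\cdot y+i\,e'\cdot y-1)\big)-\exp(-m)\,.
\]
They are harmonic in~$y$ and vanish at the origin, so the gradients of their Kelvin transforms have zero flux. Moreover $\mathbf j[h_m,h_m']=m\rho^me'-\exp(-m)\nabla h_m'$. By \eqref{bracket} and~\eqref{coef},
\begin{equation}\label{conv}
\sum_m\frac{2c_m}m\,[\nabla h_m^*,\nabla h_m'^*]\longrightarrow\De\cT\big(\phi(e\cdot y)e'\big)\qquad\text{in }C^\infty(\cA)\,.
\end{equation}
On $\cA'$ the derivatives of $h_m^*$ and $h_m'^*$ are bounded by $C_\alpha M^{|\alpha|}\exp(m(|x|^{-1}-1))$. Since $1-r^{-1}\geq\frac13\log r$ for $1\leq r\leq3$, and $M/2\leq m\leq M$, these functions satisfy~\eqref{wave} on~$\cA'$ with exponent~2.

Expand $b$ in a Fourier series in~$t$, multiply by a fixed cutoff in time and apply Lemma~\ref{L.dense}. We find that $b$ is a limit in $C^\infty(\cA\times I)$ of finite sums~$b'$ of fields $\sigma(t)\,\De\cT(\phi(e\cdot y)e')$, where all the functions~$\sigma$ are supported in a set on which some fixed $\sigma_0\in C^\infty_c(\operatorname{int}I)$ equals~1. Given~$b'$, list as $(Y_j,Z_j)$, $1\leq j\leq CM$, all the pairs
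\[
\Big(\frac{4c_m}m\,\sigma(t)\,\cK\nabla h_m^*\,,\ \sigma_0(t)\,\cK\nabla h_m'^*\Big)
\]
that arise from its terms, and set
\[
\xi:=\sum_jj^{-1/2}(Y_j\cos j\theta+Z_j\sin j\theta)\,.
\]
This is a divergence-free wave with zero mean. It is negligible because $\cK\nabla h-\nabla(\zeta h)$ vanishes on~$\cA$. Its drift is $b_M=\frac12\sum_j[Y_j,Z_j]$, which tends to~$b'$ on $\cA\times I$ by~\eqref{conv}.

Finally, take a sequence $b'_i\to b$. For each~$i$ choose $M=M_i$ so large that $b_M$ is within $1/i$ of~$b_i'$ in $C^i(\cA\times I)$, and that the constants in the above bounds satisfy $C_\alpha\leq e^{\eta M}$ for $|\alpha|\leq i$. The resulting diagonal family is a negligible wave whose exponents have increased by one. For $|x|\geq2$ we have $b=0$, while $b_M\to0$ by~\eqref{wave} because $c$ is small.
\end{proof}

\section{The sweeping of forces}\label{S.sweep}

The following result is the nonlinear counterpart of the sweeping of poles in~\cite{Browder,EGP}.

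\begin{proposition}\label{P.sweep}
For each~$l$ there is a constant $c\in(0,1)$, depending only on $n$ and~$l$, with the following property. Let $\overline{B(x_0,3r)}\subset D$ and let $J\Subset(0,T)$ be an open interval. Suppose that $V\in\cX_\sigma$ solves~\eqref{NS} with force $f+g$, where $f\in\cX$ and $g\in C^\infty_c(B(x_0,(1+c)r)\times J)$. Then for any $\de>0$ there are $g'\in C^\infty_c(B(x_0,(1+\frac c2)r)\times J)$ and a solution $u\in\cX_\sigma$ of~\eqref{NS} with force $f+g'$ such that
\[
\|u-V\|_{C^l(Q\setminus(B(x_0,3r)\times J))}<\de\,.
\]
\end{proposition}

By translation and scaling we may take $x_0=0$ and $r=1$. We set $s:=l+n$. The proposition is an immediate consequence of the next two lemmas. The first one shrinks the support of the force at the price of a drift.

\begin{lemma}\label{L.CL}
In this setting there are $U\in\cX_\sigma$, $g_1\in C^\infty_c(B_1\times J)$ and a divergence-free field $b\in C^\infty_c(B_{1+c}\times J)$ such that
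\begin{equation}\label{CL}
\pd_tU-\De U+\cB(U+b,U)+\nabla p=F\,,\qquad F:=f+g_1\,,
\end{equation}
and $\|U-V\|_{C^l(Q\setminus(B_{1+c}\times J))}<\de$.
\end{lemma}

\begin{proof}
Take concentric balls $B_1\subset B'\Subset B''\Subset B_{1+c}$ and open intervals $J'\Subset J''\Subset J$ with $\supp g\subset B'\times J'$. Choose $\chi\in C^\infty_c(B_{1+c})$ equal to~1 near~$\overline{B''}$, $\sigma\in C^\infty_c(J)$ equal to~1 on~$J''$, and $\vartheta\in C^\infty_c(B''\times J'')$ equal to~1 on $B'\times J'$. Using the Bogovskii operator of $B_{1+c}\setminus\overline{B''}$, define
\[
\cC w:=w-\sigma(t)\big(\chi w-\Bog(\nabla\chi\cdot w)\big)\,.
\]
This operator is bounded in all our norms and preserves~$\cX_\sigma$. The field $\cC w$ always vanishes on $B''\times J''$, and it vanishes everywhere if $w$ is supported in that set. Put
\[
Lw:=\pd_tw-\De w+\cB(V,w)+\cB(\cC w,V)\,,\qquad N(a,w):=\cB(\cC a,w)\,.
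\]
Then $N$ does not change if either argument is multiplied by $1-\vartheta$. If $w\in\cX_\sigma$ solves
\begin{equation}\label{eqw}
Lw+N(w,w)+\nabla p=g_1-g\,,
\end{equation}
then $U:=V+w$ and $b:=\cC w-w$ satisfy~\eqref{CL}.

We claim that $\|(1-\vartheta)L^{-1}(g_1-g)\|_{s+1}$ can be made arbitrarily small with $g_1\in C^\infty_c(B_1\times J')$. Let $\ell$ be a functional on~$\cX$, bounded for $\|\cdot\|_{s+1}$, that annihilates all the fields $(1-\vartheta)L^{-1}g_1$. Define a distribution on $B'\times J'$ by $\vp(h):=\ell((1-\vartheta)L^{-1}h)$. It vanishes on $B_1\times J'$, and by the Hahn--Banach theorem it suffices to show that $\vp=0$.

Since $L^{-1}\nabla q=0$, we have $\Div\vp=0$. If $w\in C^\infty_c(B'\times J')$ is divergence-free, then $\cC w=0$ and $(1-\vartheta)L^{-1}Lw=0$. By~\eqref{adj}, the distribution
\[
\Gamma_i:=-\pd_t\vp_i-\De\vp_i+\sum_j\pd_j(\vp_jV_i-V_j\vp_i)
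\]
annihilates every such~$w$, so it is curl-free. It is also divergence-free, because $\vp_jV_i-V_j\vp_i$ is antisymmetric. Thus $\Gamma$, tested against any function of time, is harmonic in~$B'$ and vanishes in~$B_1$. It follows that $\Gamma=0$.

Hence $\vp$ solves a backward heat equation with smooth lower order terms and no pressure, and in particular it is smooth. We now use the unique continuation theorem for parabolic inequalities (see~\cite{SS} or \cite[Theorem~4.1]{ESS}): a smooth vector field that satisfies $|\pd_t\vp+\De\vp|\leq C(|\vp|+|\nabla\vp|)$ in $B'\times J'$ and vanishes on $B_1\times J'$ is identically zero. This proves the claim.

Let $w^0:=L^{-1}(g_1-g)$ and $w^\flat:=(1-\vartheta)w^0$. The field $w=w^0+z$ solves~\eqref{eqw} if
\[
Lz+N(w^\flat,z)+N(z,w^\flat)+N(z,z)+\nabla p=-N(w^\flat,w^\flat)\,.
\]
The constants $K$ and $K_s$ of the linear part stay bounded as $\|w^\flat\|_{s+1}\to0$. Lemmas \ref{L.lin} and~\ref{L.nonlin} therefore give a solution with $\|z\|_{s+1}\leq C\|w^\flat\|_{s+1}^2$. Outside $B_{1+c}\times J$ we have $U-V=w^\flat+z$, which is as small as we wish.
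\end{proof}

The second lemma removes the drift.

\begin{lemma}\label{L.realize}
Let $c$ be small enough, depending only on $n$ and~$l$, and let $U,b,F$ be as in Lemma~\ref{L.CL}. For any $\de>0$ there are $g_2\in C^\infty_c(B_{1+c/2}\times J)$ and a solution $u\in\cX_\sigma$ of~\eqref{NS} with force $F+g_2$ such that $\|u-U\|_{C^l(Q\setminus(B_3\times J))}<\de$.
\end{lemma}

\begin{proof}
Set
\[
k:=2(2s+2)^2+2s+1\,,\qquad\ep:=2^{-M/(6k+24)}\,,
\]
so that $2^{-M/6}=\ep^{k+4}$. The number of operations on waves performed below depends only on~$k$. Hence all the exponents~$\kappa$ that appear are bounded in terms of~$k$, and we can fix $c=c(n,l)$ so small that they all satisfy
\begin{equation}\label{cost}
e^{\kappa\eta M}\leq\ep^{-1/2}\,.
\end{equation}

Take $\xi$ and $b_M$ from Lemma~\ref{L.drift}, with $I\subset J$, and let $X:=\pd_\theta\xi$. Choose $\chi\in C^\infty_c(B_{1+c/2})$ equal to~1 on~$B_1$ and put $\beta:=\chi(b-b_M)$. Then $b_M+\beta\to b$ in $C^\infty(Q)$. We look for a solution of the form
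\[
u=\ep^{-1}X+w\,,\qquad\theta=t/\ep^2\,.
\]
With $\cN(w):=\pd_tw-\De w+\cB(\ep^{-1}X+\beta+w,w)-F$, we have
\begin{equation}\label{split}
\pd_tu-\De u+\cB(u,u)-F=\cN(w)-\cB(\beta,w)+\ep^{-1}\big((\pd_t-\De)X+\cB(u,X)\big)\,.
\end{equation}
Here the time derivatives are taken after substituting $\theta=t/\ep^2$.

\smallskip
\emph{Step 1: An approximate solution.} Let $w\app:=\sum_{j=0}^{k+2}\ep^jw_j(x,t,\theta)$, with $w_0$ independent of~$\theta$. In this step $t$ and $\theta$ are independent variables. For $-1\leq j\leq k$, the coefficient of $\ep^j$ in $\cN(w\app)$ is
\[
E_j:=\pd_\theta w_{j+2}+\cB(X,w_{j+1})+T_j\,,
\]
where $T_{-1}:=0$ and
\[
T_j:=\pd_tw_j-\De w_j+\cB(\beta,w_j)+\sum_{i=0}^j\cB(w_i,w_{j-i})-\de_{j0}F\,.
\]
We will make every $E_j$ negligible by taking $w_j=\bw_j+\tw_j$, where $\bw_j\in\cX_\sigma$ has all its derivatives of size $O(e^{\kappa\eta M})$ and $\tw_j$ is a divergence-free wave with zero mean.

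We need an averaging identity. By Cartan's formula, $\cB(a,w)$ differs from the Lie derivative $\mathcal L_aw$ of the 1-form~$w$ by a gradient. Moreover $\lan\mathcal L_X\mathcal L_\xi+\mathcal L_\xi\mathcal L_X\ran=\lan\pd_\theta\mathcal L_\xi^2\ran=0$ and $\mathcal L_\xi\mathcal L_X-\mathcal L_X\mathcal L_\xi=\mathcal L_{[\xi,X]}$. So if $w$ does not depend on~$\theta$,
\begin{equation}\label{aver}
\big\lan\cB(X,\cB(\xi,w))\big\ran=-\cB(b_M,w)+\nabla q\,.
\end{equation}

Let $w_0=\bw_0$ solve~\eqref{CL} with $b_M+\beta$ in place of~$b$. Lemma~\ref{L.nonlin}, applied to $w_0-U$, shows that for large~$M$ such a solution exists, is bounded in every norm and tends to~$U$. By interpolation the convergence holds in $C^\infty(Q)$. Hence the operators
\[
L_0z:=\pd_tz-\De z+\cB(w_0+b_M+\beta,z)+\cB(z,w_0)
\]
satisfy the estimates of Lemma~\ref{L.lin} uniformly in~$M$. Starting from $\tw_0:=0$, define successively for $j=0,1,\dots$
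\begin{align*}
G_j&:=\pd_\theta^{-1}\big(\cB(X,\tw_j)+T_{j-1}\big)\,,\\
\bw_j&:=L_0^{-1}\Big\lan\cB(X,G_j)-\sum_{i=1}^{j-1}\cB(w_i,w_{j-i})\Big\ran\qquad(\text{for }j\geq1)\,,\\
\tw_{j+1}&:=-\Pi\big(\cB(\xi,\bw_j)+G_j\big)\,.
\end{align*}
Each term of $T_{j-1}$ that depends on~$\theta$ has a wave as a factor. So $G_j$ is a wave, and the asserted bounds follow by induction.

By Lemma~\ref{L.proj}, the last definition makes $E_{j-1}-\lan E_{j-1}\ran$ negligible. As for the means, $\lan E_{-1}\ran=0$. The operator $\cB(X,\cdot)$ preserves negligible families, so for $j\geq0$ identity~\eqref{aver} shows that $\lan E_j\ran$ equals, up to a negligible term,
\[
\cB(b_M,\bw_j)-\lan\cB(X,G_j)\ran+\lan T_j\ran\,.
\]
This is a gradient by the definition of~$\bw_j$. We conclude that
\[
\cN(w\app)=\nabla q+\sum_{j=-1}^k\ep^j(E_j\inn+E_j\out)+\varrho_0\,,
\]
where $\varrho_0$ and its derivatives in $(x,t,\theta)$ are $O(\ep^{k+1}e^{\kappa\eta M})$.

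\smallskip
\emph{Step 2: The equation for the error.} From now on $\theta=t/\ep^2$. Write $w=w\app+z$ and recall that $X=\nabla q+X\inn+X\out$. In~\eqref{split}, the gradients go into the pressure. The term $-\cB(\beta,w)$, the terms $\ep^jE_j\inn$ and $\ep^{-1}((\pd_t-\De)X\inn+\cB(u,X\inn))$ are compactly supported in $B_{1+c/2}\times J$, and we let $g_2$ be their sum. The remaining terms add up to a gradient if $z\in\cX_\sigma$ solves
\begin{equation}\label{eqz}
L_\ep z+\cB(z,z)+\nabla p=-\varrho\,,
\end{equation}
where
\begin{align*}
L_\ep z&:=\pd_tz-\De z+\cB(\ep^{-1}X+\beta+w\app,z)+\cB(z,w\app+\ep^{-1}X\out)\,,\\
\varrho&:=\varrho_0+\sum_{j=-1}^k\ep^jE_j\out+\ep^{-1}\big((\pd_t-\De)X\out+\cB(\ep^{-1}X+w\app,X\out)\big)\,.
\end{align*}
Each time derivative costs a factor $\ep^{-2}$. By \eqref{out} and~\eqref{cost}, the source and the constant $K_s$ of~$L_\ep$ satisfy
\begin{equation}\label{sizes}
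\|\varrho\|_s\leq C\ep^{k-2s}\,,\qquad K_s\leq C\ep^{-2s-2}\,.
\end{equation}

\smallskip
\emph{Step 3: A uniform $L^2$ estimate.} We claim that for large~$M$
\begin{equation}\label{L2}
\|L_\ep^{-1}G\|_0\leq C\|G\|_0\qquad\text{for all }G\in\cX\,,
\end{equation}
with $C$ independent of~$M$. The idea is to absorb the large transport term into a change of variables. Let $\Phi(\cdot,t)$ be the time-one flow, at frozen~$t$, of the divergence-free field
\[
Z:=\ep\xi+\tfrac12\ep^2\pd_\theta^{-1}[\xi,X]\,.
\]
It preserves volume, equals the identity near~$\pd D$ and tends to the identity in $C^3(\overline D)$, uniformly in~$t$. By Duhamel's formula, the divergence-free field $Y:=(\pd_t\Phi)\circ\Phi^{-1}$ is
\[
Y=\int_0^1(e^{\tau Z})_*\,\pd_tZ\,d\tau=\pd_tZ-\tfrac12[Z,\pd_tZ]+O(\ep^{1/2})=\ep^{-1}X-b_M+O(\ep^{1/2})\,.
\]
The errors are measured in $C^1(\overline D)$, uniformly in~$t$. We have used~\eqref{cost} and the expansion $\pd_tZ=\ep^{-1}X+\frac12[\xi,X]-b_M+O(\ep e^{\kappa\eta M})$. Consequently
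\[
L_\ep z=\pd_tz-\De z+\cB(Y,z)+R_\ep z\,,\qquad R_\ep z=\cB(a_\ep,z)+\cB(z,d_\ep)\,,
\]
where $a_\ep\to U+b$ and $d_\ep\to U$ in the same norm. The coefficients of the formal adjoint $R_\ep^*$ thus converge uniformly to those of a fixed smooth first order operator~$R^*$.

Let $z:=L_\ep^{-1}G$. Let $\vp$ be the divergence-free solution of
\[
-\pd_t\vp-\De\vp+R^*\vp+\nabla q=\Phi_*^{-1}z
\]
that vanishes on~$\pd D$ and at $t=T$. Lemma~\ref{L.lin} with $s=0$, reversed in time and extended by density to $L^2$ sources, gives $\|\vp\|_1+\|\nabla q\|_0\leq C\|z\|_0$. The push-forward $\psi:=\Phi_*\vp$ is divergence-free, vanishes on~$\pd D$ and at $t=T$, and satisfies $\pd_t\psi+[Y,\psi]=\Phi_*\pd_t\vp$. By~\eqref{adj},
\[
\int_QG\cdot\psi=\int_Qz\cdot\big(-\Phi_*\pd_t\vp-(\De-R_\ep^*)\Phi_*\vp\big)\,.
\]
The operator $\Phi_*^{-1}(\De-R_\ep^*)\Phi_*-(\De-R^*)$ is of second order in~$x$, and its coefficients tend to zero uniformly. Hence
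\[
\int_QG\cdot\psi=\int_Qz\cdot(z-\Phi_*\nabla q)+o(1)\|z\|_0^2\,.
\]
Now $\|\Phi_*\nabla q-\nabla(q\circ\Phi^{-1})\|_0=o(1)\|\nabla q\|_0$, and $z$ is orthogonal to gradients. So the right side is $(1+o(1))\|z\|_0^2$. As $\|\psi\|_0\leq C\|z\|_0$, this proves~\eqref{L2}.

\smallskip
\emph{Step 4: Conclusion.} By \eqref{lin}, \eqref{sizes} and~\eqref{L2}, we may apply Lemma~\ref{L.nonlin} to~\eqref{eqz} with $\Lambda=C\ep^{-(2s+2)^2}$, because the choice of~$k$ gives $\Lambda^2\|\varrho\|_s\leq C\ep$. We obtain a solution $z\in\cX_\sigma$ with $\|z\|_{s+1}\to0$. All the waves vanish outside $B_3\times J$, so in that region
\[
u=w_0+\sum_{j=1}^{k+2}\ep^j\bw_j+z\,,
\]
which tends to~$U$ in~$C^l$ as $M\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S.T1}

We first extend~$v$. Fix a time~$t_0$ with $\Om(t_0)\neq\emptyset$. Take $\chi\in C^\infty_c(\RR^n)$ equal to~1 near $\Om(t_0)$ and such that $\supp\chi\times\{t_0\}$ lies in the domain of~$v$. As $\RR^n\setminus\Om(t_0)$ is connected, there is a bounded connected smooth open set $O\supset\supp\nabla\chi$ whose closure misses $\Om(t_0)$. For $t$ near~$t_0$, the field
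\[
\chi v-\Bog(\nabla\chi\cdot v)
\]
is divergence-free, since $\int\nabla\chi\cdot v\,dx=0$, and it equals $v$ near~$\Om$. A partition of unity in time then yields a divergence-free field $V\in C^\infty_c(\RR^{n+1})$ equal to~$v$ near~$\Om$. Cutting off the pressure too, we see that $V$ solves~\eqref{NS} with a force $f\in C^\infty_c(\RR^{n+1}\setminus\Om)$.

Next we sweep this force away. Let $\Sigma_R:=\overline{B_R}\times[-R,R]$ be any cylinder that contains~$\Om$, and fix a point $x_*$ with $|x_*|=R+3$. For each $(x,t)\in\supp f$ there is a path from $x$ to~$x_*$ in $\RR^n\setminus\Om(t)$. As $\Om$ is compact, there are $r<1$ and a bounded open interval $J\ni t$ such that $B(x',3r)\times J$ misses~$\Om$ for every point~$x'$ of the path. By a partition of unity, $f$ is a finite sum of forces, each supported in one such set $B(x,r)\times J$.

Take a ball~$D$ and a time interval so large that the corresponding cylinder~$Q$ contains $\Sigma_R$, the support of~$V$ and the closures of all the sets $B(x',3r)\times J$ in its interior. After a translation in time, $V\in\cX_\sigma$. Let $c$ be the constant of Proposition~\ref{P.sweep}. On each path choose points $x=x_0,x_1,\dots,x_m=x_*$ with $|x_{i+1}-x_i|\leq cr/2$, so that
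\[
B(x_i,(1+\tfrac c2)r)\subset B(x_{i+1},(1+c)r)\,.
\]
Applying the proposition at $x_0,\dots,x_m$ in turn replaces one piece of the force by a force supported in $B(x_*,2)\times J$, and leaves the other pieces unchanged. We do this for every piece. The total number of steps is fixed in advance because $c$ does not depend on the solution, and each step changes the solution by an arbitrarily small amount in $C^l(\Om)$. We obtain a solution~$u_1$ of the unforced equations near~$\Sigma_R$ with $\|u_1-v\|_{C^l(\Om)}<\de/2$.

The cylinder $\Sigma_R$ satisfies the same hypothesis as~$\Om$, so the argument can be repeated. It gives unforced solutions $u_{j+1}$ near $\Sigma_{R+j}$ with
\[
\|u_{j+1}-u_j\|_{C^{l+j}(\Sigma_{R+j-1})}<2^{-j-1}\de\qquad(j\geq1)\,.
\]
These fields converge in $C^\infty_{\mathrm{loc}}(\RR^{n+1})$ to a divergence-free field~$u$ with $\|u-v\|_{C^l(\Om)}<\de$. The smooth field $\pd_tu-\De u+u\cdot\nabla u$ is curl-free, so it is the gradient of a smooth function. This proves the theorem.

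\begin{proof}[Proof of Corollary~\ref{C1}]
The set of global unforced solutions is separable in $C^\infty_{\mathrm{loc}}$. Let $(v_j)$ be a dense sequence in it, with each term repeated infinitely often. Start with $u_0:=0$ and $R_0:=1$. Given $u_{j-1}$ and $R_{j-1}$, choose $a_j$ so that $\Sigma_{R_{j-1}}$ and $\Sigma_j+(a_j,0)$ are disjoint. Theorem~\ref{T1} gives a global solution~$u_j$ that is within $2^{-j}$, in the $C^j$ norm, of $u_{j-1}$ on the first set and of $v_j(\cdot-a_j,\cdot)$ on the second. Take $R_j>R_{j-1}+1$ so that $\Sigma_{R_j}$ contains both sets. The limit $u:=\lim u_j$ is a global solution with $\|u(\cdot+a_j,\cdot)-v_j\|_{C^j(\Sigma_j)}\leq2^{1-j}$. Its translates approximate every global solution and hence, by Theorem~\ref{T1}, every local one.
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{S.T2}

In this section $|\cdot|$ and $(\cdot,\cdot)$ denote the norm and inner product of $L^2(\TT^2)$, and $A:=-\De$. The eigenvalues of~$A$ on~$H$ are the positive integers that are sums of two squares. For an eigenvalue~$\la$, let $P_\la$ be the projection onto the modes with eigenvalue at most~$\la$.

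We use some standard facts about two-dimensional periodic flows~\cite{CF}. The semigroup is jointly continuous on $[0,\infty)\times H$. A solution with datum in $H\cap H^1$ is continuous in~$H^1$ for $t\geq0$ and in~$H^2$ for $t>0$, and $|Au(t)|\leq Ct^{-1/2}$ for $t\leq1$. If the datum is in~$H^2$, then $|Au(t)|$ is bounded for $t\leq1$. Finally, the nonlinear term is orthogonal to both $u$ and~$Au$.

Consider the function
\[
\cQ(u):=((A-\la)u,u)-\frac{|f|^2}{4\la}
\]
on $H\cap H^1$. By the orthogonality relations, $\frac d{dt}\cQ(u)=2((A-\la)u,f-Au)$ along solutions. Completing the square, we get
\begin{equation}\label{mono}
\frac d{dt}\big(e^{2\la t}\cQ(u)\big)=-2e^{2\la t}\,\big|(A-\la)u-\tfrac12f\big|^2\,.
\end{equation}
In particular the set $\{\cQ\leq0\}$ is forward invariant. On this set, the quantity $E(u):=|u|^2+|f|^2+1$ satisfies
\begin{equation}\label{back}
\frac d{dt}E(u)=-2|\nabla u|^2+2(f,u)\geq-(2\la+1)E(u)\,.
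\end{equation}

The first lemma is essentially due to Constantin, Foias, Kukavica and Majda~\cite{CFKM}. We include its short proof.

\begin{lemma}\label{L.CFKM}
For each $a\in P_\la H$ there is a solution~$u$, defined for all $t\in\RR$, such that $P_\la u(0)=a$ and $\cQ(u(t))\leq0$ for all~$t$.
\end{lemma}

\begin{proof}
As the eigenvalues are integers, $\cQ(u)\leq0$ implies
\begin{equation}\label{cone}
|u-P_\la u|^2\leq\la|P_\la u|^2+|f|^2\,.
\end{equation}
Every $h\in P_\la H$ has $\cQ(h)\leq0$. By \eqref{back} and~\eqref{cone}, $|h|^2\leq C_j(1+|P_\la S(t)h|^2)$ for $0\leq t\leq j$. Thus $P_\la S(t)$ is a proper homotopy between the identity and $P_\la S(j)$ on the finite-dimensional space $P_\la H$. By degree theory there is $h_j\in P_\la H$ with $P_\la S(j)h_j=a$.

Let $u_j(t):=S(t+j)h_j$. By~\eqref{cone}, $u_j(0)$ is bounded in~$H$. By~\eqref{back} and the inequality $\cQ\leq0$, the sequence $u_j(-i)$ is bounded in~$H^1$ for each integer $i\geq0$. A diagonal subsequence converges in~$H$ at all these times. The limit defines the desired solution, because the semigroup is continuous and $\{\cQ\leq0\}$ is closed in~$H$.
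\end{proof}

Fix a trigonometric polynomial $a\in H$. By a theorem of Richards~\cite{Richards}, the increasing sequence $(\la_i)$ of sums of two squares satisfies $\limsup\,(\la_{i+1}-\la_i)/\log\la_i\geq\frac14$. From now on $\la$ tends to infinity along eigenvalues such that
\begin{equation}\label{gap}
\text{there is no eigenvalue in }(\la,\la+\tfrac15\log\la)\,.
\end{equation}
For large~$\la$ we have $a\in P_\la H$. Let $u$ be the solution given by Lemma~\ref{L.CFKM}, and write
\[
u(0)=a+q_\la\,,\qquad\Theta:=((A-\la)q_\la,q_\la)\,.
\]
The inequality $\cQ(u(0))\leq0$ only gives $\Theta\leq C\la$. The key step is to gain a power of~$\la$.

\begin{lemma}\label{L.gain}
There are constants $C$ and $\gamma\in(0,\frac18)$, independent of~$\la$, such that $\Theta\leq C\la^{1-4\gamma}$.
\end{lemma}

\begin{proof}
Let $E_0:=E(u(0))$. By~\eqref{back}, $E(u(t))\leq3E_0e^{-2\la t}$ for $-1\leq t\leq0$. Consider
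\[
m(t):=(u(t),\phi)\,,\qquad\phi:=a-\la^{-1}Aa\,.
\]
The field $\phi$ is bounded in~$C^2$ uniformly in~$\la$, so the equation gives
\[
|m'|=\Big|(f,\phi)-(u,A\phi)+\int(u\otimes u):\nabla\phi\,dx\Big|\leq CE(u)\,.
\]
Since $m(0)=|a|^2-\la^{-1}|\nabla a|^2$, it follows that
\[
m(t)\geq|a|^2-C\la^{-1}E_0e^{-2\la t}\qquad(-1\leq t\leq0)\,.
\]
Now apply the inequality $|r|^2\geq-2\la(r,a)-\la^2|a|^2$ to $r=(A-\la)u-\frac12f$. As $((A-\la)u,a)=-\la m$, we find
\[
\big|(A-\la)u-\tfrac12f\big|^2\geq2\la^2m+\la(f,a)-\la^2|a|^2\geq\la^2|a|^2-C\la E_0e^{-2\la t}\,.
\]
Let $1\leq\sigma\leq2\la$ and integrate~\eqref{mono} over $[-\sigma/2\la,0]$. Because $\cQ\leq0$ at the left endpoint,
\[
\cQ(u(0))\leq-\la|a|^2(1-e^{-\sigma})+CE_0\sigma\,.
\]
On the other hand, $\cQ(u(0))=\Theta-\la|a|^2+|\nabla a|^2-|f|^2/4\la$. The two terms $\la|a|^2$ cancel, and we are left with
\begin{equation}\label{key}
\Theta\leq\la|a|^2e^{-\sigma}+C_1E_0\sigma\,,
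\end{equation}
where $C_1\geq1$ does not depend on $\la$ or~$\sigma$.

By~\eqref{gap}, $E_0=E(a)+|q_\la|^2\leq E(a)+5\Theta/\log\la$. Choose $\sigma:=(\log\la)/(10C_1)$, which is admissible for large~$\la$. Then~\eqref{key} becomes
\[
\Theta\leq|a|^2\la^{1-\frac1{10C_1}}+\tfrac1{10}E(a)\log\la+\tfrac12\Theta\,,
\]
and the lemma holds with $\gamma:=1/(40C_1)$.
\end{proof}

This bound still allows $q_\la$ to be large in~$H$. However, it forces $q_\la$ to be small in the subcritical Besov space $B^{-1+2\gamma}_{\infty,\infty}$:

\begin{lemma}\label{L.Besov}
The quantity $\ep_\la:=\sup_{t>0}t^{\frac12-\gamma}\|e^{t\De}q_\la\|_{L^\infty}$ tends to zero.
\end{lemma}

\begin{proof}
The number $r_2(\mu)$ of points of~$\ZZ^2$ on the circle of radius $\sqrt\mu$ is at most $C\mu^\gamma$, by the divisor bound. Also $e^{-2t\mu}\leq C(t\mu)^{-1+2\gamma}$. Applying the Cauchy--Schwarz inequality to the Fourier series of~$q_\la$, and summing over integers~$\mu$, we obtain
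\[
\|e^{t\De}q_\la\|_{L^\infty}^2\leq C\Theta\sum_{\mu>\la}\frac{r_2(\mu)\,e^{-2t\mu}}{\mu-\la}\leq C\Theta\,t^{-1+2\gamma}\sum_{\mu>\la}\frac{\mu^{-1+3\gamma}}{\mu-\la}\,.
\]
Splitting the last sum at $\mu=2\la$ shows that it is at most $C\la^{-1+3\gamma}\log\la$. By Lemma~\ref{L.gain}, $\ep_\la^2\leq C\la^{-\gamma}\log\la$.
\end{proof}

We finish with a perturbation argument in the manner of Kato~\cite{Kato}. Let $v(t):=S(t)a$, which is bounded on $\TT^2\times[0,1]$, and $w:=u-v$. With $\mathbb P$ the Leray projection,
\[
w(t)=e^{t\De}q_\la-\int_0^te^{(t-t')\De}\,\mathbb P\Div(w\otimes w+v\otimes w+w\otimes v)(t')\,dt'\,.
\]
The operator $e^{t\De}\mathbb P\Div$ has norm at most $Ct^{-1/2}$ on~$L^\infty$, since its kernel is the periodization of a gradient of the Oseen kernel. Therefore the function $n(t):=\sup_{0<t'\leq t}(t')^{\frac12-\gamma}\|w(t')\|_{L^\infty}$ satisfies, for $t\leq1$,
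\[
n(t)\leq\ep_\la+C_2t^{1/2}\,n(t)+C_2t^\gamma\,n(t)^2\,,
\]
with $C_2$ independent of~$\la$. For each~$\la$ we have $u(0)\in H^1$, so $\|w(t)\|_{L^\infty}=O(t^{-1/4})$ by Agmon's inequality. Hence $n(t)$ is continuous and tends to zero with~$t$.

Fix any $\tau\in(0,1]$ with $C_2\tau^{1/2}\leq\frac12$. For large~$\la$, a continuity argument gives $n(\tau)\leq4\ep_\la$. By Lemma~\ref{L.Besov}, $u(\tau)$ converges uniformly to $S(\tau)a$ as $\la\to\infty$. Since $u(\tau)\in\cG$, the state $S(\tau)a$ lies in the closure of~$\cG$ in~$H$. Letting $\tau\to0$, so does~$a$. Trigonometric polynomials are dense in~$H$, so the first part of the theorem is proved.

Suppose now that $f$ and $v_0\in H$ are smooth. For $\tau>0$ the map $S(\tau)$ is continuous from $H$ to $C^\infty(\TT^2)$ and preserves~$\cG$, and $S(\tau)v_0\to v_0$ in~$C^\infty$ as $\tau\to0$. Hence $v_0$ is a limit in~$C^\infty$ of elements of~$\cG$. The second part of the theorem follows from the continuous dependence of smooth solutions on their initial data.

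\end{document}
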